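\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\CH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\be}{\mathbf e}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ud}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Inequalities on Matrix Spaces]
{Sharp Hardy--Littlewood--Sobolev Inequalities and Complementary Series on Matrix Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the real, complex and quaternionic square matrices of any size, we determine the best constant and all extremal functions in the Hardy--Littlewood--Sobolev inequality for the Fourier multiplier $|\det|^{-2s}$. The result covers every $s>0$ for which the multiplier is locally integrable. Equivalently, the normalized Knapp--Stein operator is a contraction from $L^p$ to $L^{p'}$ at the invariant exponent, along the whole of Stein's complementary series for $\SL_{2r}$. The same holds for the complex symmetric and the quaternionic skew-Hermitian matrices, that is, for $\Sp_{2r}(\C)$ and $\Sp(r,r)$. When $r=1$ these statements are cases of Lieb's theorem. We deduce sharp Sobolev and logarithmic Sobolev inequalities on the associated Grassmannians and on the compact symplectic groups.
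\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1983, E. Lieb (\cite{L83}) found the best constant in the conformally invariant Hardy--Littlewood--Sobolev inequality. With $\widehat F(\zeta)=\int F(x)e^{-2\pi i\langle x,\zeta\rangle}\ud x$, his theorem reads
\begin{equation}\label{lieb}
\int_{\R^n}|\zeta|^{-2s}|\widehat F(\zeta)|^2\ud\zeta\le
\pi^s\,\frac{\Gamma(\frac n2-s)}{\Gamma(\frac n2+s)}
\left(\frac{\Gamma(n)}{\Gamma(\frac n2)}\right)^{\frac{2s}n}\|F\|_p^2,
\end{equation}
where $0<s<\frac n2$ and $p=\frac{2n}{n+2s}$. W. Beckner (\cite{B92}, \cite{B93}) derived from it the sharp Sobolev and logarithmic Sobolev inequalities on the sphere. The left-hand side of \eqref{lieb} is the invariant form of the complementary series of $\mathrm{SO}(n+1,1)$. Thus \eqref{lieb} says that the Knapp--Stein intertwining operator, normalized to fix the constants on the sphere, is a contraction from $L^p$ to $L^{p'}$. We refer to the lectures of B. {\O}rsted (\cite{O26}) for this point of view.

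The corresponding theorem for $\mathrm{SU}(n+1,1)$ is due to R. Frank and Lieb (\cite{FL12a}), after the work of D. Jerison and J. Lee (\cite{JL88}) on one exponent. M. Christ, H. Liu and A. Zhang (\cite{CLZ16a}, \cite{CLZ16b}) treated the quaternionic and octonionic analogues for part of the range of exponents. All these groups have real rank one.

In higher rank, the basic example of a complementary series was discovered by E. Stein in 1967 (\cite{S67}). It is a family of representations of $\SL_{2r}(\C)$ on functions of an $r\times r$ matrix, and its invariant form is obtained from that in \eqref{lieb} by replacing the length with the determinant. These representations and their real and quaternionic versions are among the building blocks of the unitary duals of the general linear groups (\cite{V86}). S. Sahi (\cite{Sa95}) and G. Zhang (\cite{Z95}) extended the construction to other Jordan algebras. One is led to the following problem.

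\smallskip
{\sl Does Lieb's theorem hold for Stein's complementary series? That is, do the spherical vectors give the best constant in the $L^p$-estimate of the invariant form?}
\smallskip

Rearrangement arguments do not apply directly. The multiplier is singular along a hypersurface, and for $r>1$ the convolution kernel is a distribution which is not a locally integrable function. We know of no published determination of the constant for any $r>1$. In this paper we answer the question affirmatively, for every $r$ and along the entire series.

\subsection{Sharp inequalities on matrix spaces}

Let $\F$ be $\R$, $\C$ or $\HH$, and let $V\subset\Mat_r(\F)$ be one of the following spaces:
\begin{equation}\label{table}
\begin{array}{l|l|c|c|c}
V&G&a&b&\nu\\ \hline
\Mat_r(\R)&\SL^{\pm}_{2r}(\R)&1&0&r\\
\Mat_r(\C)&\SL_{2r}(\C)&2&1&2r\\
\Mat_r(\HH)&\SL_{2r}(\HH)&4&3&4r\\
\Sym_r(\C)&\Sp_{2r}(\C)&1&1&r+1\\
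\{x\in\Mat_r(\HH)\mid x^*=-x\}&\Sp(r,r)&2&2&2r+1
\end{array}
\end{equation}
Here $\SL^\pm$ means determinant $\pm1$. The last two groups preserve, respectively, the bilinear form with matrix $\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$ and the Hermitian form with matrix $\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$. In every row,
\begin{equation}\label{ab}
\nu=a(r-1)+b+1,\qquad n:=\dim_\R V=r\nu,\qquad a\le b+1.
\end{equation}
We give $V$ the inner product $\Re\tr(x^*y)$ and the associated Lebesgue measure. For a square matrix $x$, let $\Delta(x)$ be the product of its singular values. It is multiplicative, and equals $|\det x|$ over $\R$ and $\C$. Put
\[
\Gamma_V(z):=\prod_{j=0}^{r-1}\Gamma\Big(z-\frac{ja}2\Big),\qquad
h_g(x):=\Delta\left(\begin{pmatrix}I&x^*\end{pmatrix}g^*g\begin{pmatrix}I\\x\end{pmatrix}\right)
\]
for $g\in G$, and $h(x):=h_1(x)=\Delta(I+x^*x)$. Our parameters are
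\begin{equation}\label{range}
0<s<\frac{b+1}2,\qquad p=\frac{2\nu}{\nu+2s},\qquad q=\frac{2\nu}{\nu-2s}.
\end{equation}

\begin{thm}[Best Constant and Extremal Functions]\label{thm:V}
Assume \eqref{range}. For every $F\in L^p(V)$,
\begin{equation}\label{HLS}
\int_V\Delta(\zeta)^{-2s}|\widehat F(\zeta)|^2\ud\zeta\le C_s\|F\|_p^2,
\end{equation}
where
\[
C_s=\pi^{rs}\,\frac{\Gamma_V(\frac\nu2-s)}{\Gamma_V(\frac\nu2+s)}
\left(\frac{\Gamma_V(\nu)}{\Gamma_V(\frac\nu2)}\right)^{\frac{2s}\nu}.
\]
Equality holds if and only if $F=c\,h_g^{-\nu/2-s}$ with $c\in\C$ and $g\in G$.
\end{thm}

The exponent $p$ is forced by scaling. The range of $s$ is maximal, because $\Delta^{-2s}$ is not locally integrable for $s\ge\frac{b+1}2$.

\subsection{Sharp inequalities on Grassmannians}

Let $X$ be the set of $r$-dimensional subspaces of $\F^{2r}$, required to be isotropic in the last two rows of \eqref{table}. In the last row $X$ is the compact group $\Sp(r)$. The subgroup $K=\{g\in G\mid g^*g=I\}$ acts transitively on $X$, and we use the $K$-invariant probability measure. The space $L^2(X)$ is the sum of irreducible $K$-modules $\CH_m$ indexed by the partitions $m=(m_1\ge\dots\ge m_r\ge0)$; see Section \ref{ssec:sph}. Write $f=\sum_mf_m$ accordingly, so that $f_0=\int_Xf$. The {\bf normalized intertwining operator} is
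\begin{equation}\label{mu}
A_sf:=\sum_m\mu_m(s)f_m,\qquad
\mu_m(s):=\prod_{j=1}^r\prod_{i=0}^{m_j-1}\frac{\nu-a(j-1)+2i-2s}{\nu-a(j-1)+2i+2s}.
\end{equation}
Under \eqref{range} all the $\mu_m(s)$ are positive, and $\langle A_sf,f\rangle$ is the invariant form of the complementary series. For $g\in G$ and $E\in X$, let $N_g(E)$ be the product of the $r$ singular values of $g|_E$.

\begin{thm}[Contraction Property]\label{thm:X}
Assume \eqref{range}. The operator $A_s$ maps $L^p(X)$ to $L^q(X)$ with norm one, and
\begin{equation}\label{contr}
\langle A_sf,f\rangle\le\|f\|_p^2.
\end{equation}
Equality holds if and only if $f=c\,N_g^{-\nu-2s}$ with $c\in\C$ and $g\in G$. The quotient $\langle A_sf,f\rangle/\|f\|_p^2$ has no other local maximizers in $L^p(X)\smallsetminus\{0\}$.
\end{thm}

\begin{cor}[Sobolev Inequalities]\label{cor:sob}
Assume \eqref{range}.
\begin{enumerate}
\item For every Schwartz function $F$ on $V$,
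\[
\|F\|_q^2\le C_s\int_V\Delta(\zeta)^{2s}|\widehat F(\zeta)|^2\ud\zeta.
\]
\item For $f\in L^2(X)$, one has $\|f\|_q^2\le\sum_m\mu_m(s)^{-1}\|f_m\|_2^2$.
\item For $f\in L^2(X)$ with $\|f\|_2=1$,
\[
\int_X|f|^2\log|f|^2\le2\nu\sum_m\Bigg(\sum_{j=1}^r\sum_{i=0}^{m_j-1}\frac1{\nu-a(j-1)+2i}\Bigg)\|f_m\|_2^2.
\]
\end{enumerate}
The constants in all three inequalities are best possible.
\end{cor}

We make no claim for the Jordan algebras outside \eqref{table}, such as the real symmetric matrices, or for parameters outside the complementary series.

\subsection{Main idea of the approach}

We compactify $V$ in the Grassmannian $X$ by taking graphs. In the last row of \eqref{table} this is the Cayley transform. The functional equation for the complex powers of $\Delta$ identifies the multiplier in \eqref{HLS} with $A_s$, and its gamma factor produces $C_s$.

On $X$ we follow the scheme of Frank and Lieb (\cite{FL12a}, \cite{FL12b}), which uses the center of mass argument of J. Hersch (\cite{H70}). One tests the second variation at a centered maximizer $f$ with the products $\xi^if$, where the $\xi^i$ are the coordinates of an embedding of $X$ in a sphere. This gives
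\[
\sum_i\langle A_s(\xi^if),\xi^if\rangle\le(p-1)\langle A_sf,f\rangle.
\]
One must then prove the strict opposite inequality for every non-constant $f$. We avoid concentration of maximizing sequences by the subcritical approximation of F. Hang and P. Yang (\cite{HY22}).

The new point is the opposite inequality in arbitrary rank (Theorem \ref{thm:key}). On $\CH_m$ it is an inequality for a sum of up to $2r$ rational functions of $m$, with both signs. We evaluate the sum by residues, in the manner of the Perelomov--Popov formulas for Casimir operators. The factors belonging to the empty rows of $m$ telescope. What remains either has a favorable sign or is monotone in each of the other rows. This is where the condition $a\le b+1$ is used.

\subsection{Structure of the paper}

Section \ref{sec:X} recalls the geometry and the spherical functions of $X$. In Section \ref{sec:A} we prove the invariance and the boundedness of $A_s$, and relate it to the Fourier transform on $V$. Section \ref{sec:key} is devoted to Theorem \ref{thm:key}. The results stated above are proved in Section \ref{sec:proof}.

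\section{Harmonic Analysis on $X$}\label{sec:X}

\subsection{Spherical functions}\label{ssec:sph}

The manifold $X$ is a compact symmetric space of rank $r$. A tangent vector at $E$ is a linear map $T\colon E\to E^\perp$, and we give it the squared length $4\Re\tr(T^*T)$. Let $D$ be the Laplacian. The $K$-orbit of a pair $(E,E')$ is determined by its principal angles, which we write as $\theta_1/2,\dots,\theta_r/2$ with $\theta_j\in[0,\pi]$. We need the two kernels
\[
k(E,E'):=\prod_{j=1}^r\sin\frac{\theta_j}2,\qquad
\omega(E,E'):=\frac1r\sum_{j=1}^r\cos\theta_j.
\]
Let $\be_1,\dots,\be_r$ be the standard basis of $\mathbb Z^r$. For a partition $m$, put
\[
\rho_j:=\frac{b+a(r-j)}2\quad(1\le j\le r+1),\qquad y_j:=m_j+\rho_j\quad(1\le j\le r).
\]
Note that $2\rho_1+1=\nu$. We use the following classical facts. For the first two, see \cite[Chapters I and V]{H84}. The third is the recurrence formula for Jacobi polynomials in several variables with two equal parameters (\cite{Vr84}, \cite{vD99}; see also \cite{Z95}).

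\begin{enumerate}
\item For fixed $E'$, the density of $\theta$ is proportional to
\[
\prod_j\sin^b\theta_j\prod_{i<j}|\cos\theta_i-\cos\theta_j|^a.
\]
\item The decomposition $L^2(X)=\bigoplus_m\CH_m$ is multiplicity free, and $D$ acts on $\CH_m$ by $-\lambda_m$, where $\lambda_m=\sum_j(y_j^2-\rho_j^2)$. The spherical function $\varphi_m(\theta)$, normalized by $\varphi_m(0)=1$, is real. An integrable $K$-invariant kernel $\kappa$ acts on $\CH_m$ by the scalar $\int_X\kappa\varphi_m$.
\item One has
\begin{equation}\label{pieri}
\omega\,\varphi_m=\sum_{j=1}^r\sum_{\epsilon=\pm1}w_j^\epsilon(m)\,\varphi_{m+\epsilon\be_j},
\end{equation}
where
\begin{equation}\label{w}
w_j^\epsilon(m)=\frac1{2r}\cdot\frac{\epsilon y_j+\frac b2}{\epsilon y_j}\prod_{i\ne j}\frac{(\epsilon y_j+\frac a2)^2-y_i^2}{y_j^2-y_i^2}.
\end{equation}
\end{enumerate}

If $b=0$, the fraction $(\epsilon y_j+\frac b2)/(\epsilon y_j)$ is read as $1$. If $b=0$ and $m_r=0$, the index $m-\be_r$ is read as $m+\be_r$. With these conventions $w_j^\epsilon(m)$ is positive when $m+\epsilon\be_j$ is a partition, and is zero otherwise. Terms with zero coefficient are always omitted. Taking $\theta=0$ in \eqref{pieri} gives $\sum_{j,\epsilon}w_j^\epsilon(m)=1$. Taking $m=0$ gives $\omega=\varphi_{\be_1}$.

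\subsection{Coordinate functions}

Let $\fp$ be the space of Hermitian matrices in the Lie algebra of $G$, with the inner product $\Re\tr(YY')$. Then $G=K\exp\fp$, and the elements of $\fp$ have trace zero. Let $P_E$ be the orthogonal projection onto $E\in X$. The matrix
\[
\xi(E):=(2r)^{-1/2}(2P_E-I)
\]
belongs to $\fp$; in the last two rows of \eqref{table} this is because both $E$ and $E^\perp$ are isotropic. Let $\xi^i$ be its coordinates in an orthonormal basis of $\fp$. Since $\Re\tr(P_EP_{E'})=\sum_j\cos^2(\theta_j/2)$, we have
\begin{equation}\label{xixi}
\sum_i\xi^i(E)\xi^i(E')=\omega(E,E'),\qquad\sum_i(\xi^i)^2=1.
\end{equation}
In particular $\xi^i\in\CH_{\be_1}$, and $D\xi^i=-\nu\xi^i$.

\begin{lem}\label{lem:mult}
Let $T$ be an operator that acts on each $\CH_m$ by a scalar $\tau_m$. For $f\in\CH_m$, the function $\xi^if$ lies in the sum of the spaces $\CH_{m\pm\be_j}$, and
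\[
\sum_i\xi^i\,T(\xi^if)=\Big(\sum_{j,\epsilon}w_j^\epsilon(m)\,\tau_{m+\epsilon\be_j}\Big)f.
\]
\end{lem}

\begin{proof}
First let $T$ be the orthogonal projection onto some $\CH_{m'}$, with kernel $\kappa$. By \eqref{xixi}, the kernel of $\sum_i\xi^iT\xi^i$ is $\omega\kappa$, so the formula follows from \eqref{pieri}. Pairing it with $f$ shows that $\sum_i\|T(\xi^if)\|_2^2=0$ unless $m'=m\pm\be_j$ for some $j$. This proves the first assertion. The formula for general $T$ follows by linearity.
\end{proof}

\subsection{Action of $G$ and the open cell}

We have the cocycle identity $N_{gg'}(E)=N_g(g'E)N_{g'}(E)$, and $N_g=1$ for $g\in K$. If $U$ and $U'$ are orthonormal frames of $E$ and $E'$, then $k(E,E')$ is the value of $\Delta$ on the $2r\times2r$ matrix $(U\ U')$. As $\Delta(g)=1$, it follows that
\begin{equation}\label{kcov}
k(gE,gE')=\frac{k(E,E')}{N_g(E)N_g(E')}.
\end{equation}

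For $Y\in\fp$, put
\[
\xi_Y(E):=\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\log N_{\exp(tY)}(E)=\Re\tr(P_EY).
\]
The functions $\xi_Y$ form the real span of the $\xi^i$. The flow $\exp(tY)$ has velocity $(I-P_E)YP_E$ at $E$, and this vector is $2\nabla\xi_Y$. Its divergence is $-2\nu\xi_Y$. By the cocycle identity and $G=K\exp\fp$, the Jacobian of every $g\in G$ is therefore $N_g^{-2\nu}$.

For $z\in\C$ define
\[
(\pi_z(g)f)(E):=N_g(E)^{-\nu-2z}f(gE).
\]
This is a right action of $G$. Under \eqref{range}, $\pi_s(g)$ is an isometry of $L^p(X)$. For smooth $f$,
\begin{equation}\label{inf}
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\pi_z(\exp tY)f=D(\xi_Yf)-\xi_YDf-2z\,\xi_Yf.
\end{equation}

For $x\in V$, let $E_x\in X$ be the column span of $\binom Ix$. These subspaces form an open subset of $X$ of full measure, and
\begin{equation}\label{chart}
k(E_x,E_{x'})=\frac{\Delta(x-x')}{h(x)^{1/2}h(x')^{1/2}},\qquad N_g(E_x)^2=\frac{h_g(x)}{h(x)}.
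\end{equation}
The translations of $V$ are induced by elements of $G$. The formula for their Jacobians shows that the measure of $X$ is $v^{-1}h(x)^{-\nu}\ud x$, where $v:=\int_Vh^{-\nu}$.

Let $\Re z>\frac{a(r-1)}2$. In the variables $\sin^2(\theta_j/2)$, the integral of $k^{2z-\nu}$ is Selberg's integral. It converges absolutely and equals
\begin{equation}\label{c}
c(z):=\int_Xk(E,E')^{2z-\nu}\ud E=\frac{\Gamma_V(z)\,\Gamma_V(\nu)}{\Gamma_V(\frac\nu2)\,\Gamma_V(\frac\nu2+z)}.
\end{equation}
Since $k(E_x,E_0^\perp)=h(x)^{-1/2}$, we have $\int_Vh^{-\nu/2-z}=v\,c(z)$. As $z\to+\infty$, the left-hand side is asymptotic to $(\pi/z)^{n/2}$ by Laplace's method. Hence
\begin{equation}\label{v}
v=\pi^{n/2}\,\Gamma_V(\tfrac\nu2)/\Gamma_V(\nu).
\end{equation}

\subsection{Center of mass}

A probability measure $\sigma$ on $X$ is called {\bf centered} if $\int\xi^i\ud\sigma=0$ for all $i$. We need the following form of Hersch's lemma.

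\begin{lem}\label{lem:center}
If $\sigma$ is an absolutely continuous probability measure on $X$, then $g_*\sigma$ is centered for some $g\in G$.
\end{lem}

\begin{proof}
Put $\Psi(g):=\int\log N_g\ud\sigma$. Let $\Lambda(g)\ge1$ be the product of the $r$ largest singular values of $g$. Since $\Delta(g)=1$, we have $N_g\ge\Lambda(g)^{-1}$, and $\Lambda(g)\to\infty$ as $g\to\infty$ in $G$.

By the Cartan decomposition, there is $E'\in X$ spanned by eigenvectors of $g^*g$ for its $r$ smallest eigenvalues. Projecting $gE$ orthogonally onto $g(E'^\perp)$ gives $N_g(E)\ge\Lambda(g)k(E,E')$. The volume of the set $\{k(\cdot,E')<\delta\}$ is independent of $E'$ and tends to zero with $\delta$. Thus we can fix $\delta\in(0,1)$ such that this set has $\sigma$-measure at most $\frac14$ for every $E'$. It follows that
\[
\Psi(g)\ge\tfrac12\log\Lambda(g)+\log\delta.
\]
So $\Psi$ attains its minimum at some $g$. Differentiating $\Psi(\exp(tY)g)$ at $t=0$, we get $\int\xi_Y(gE)\ud\sigma(E)=0$ for all $Y\in\fp$.
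\end{proof}

\section{Intertwining Operators $A_s$}\label{sec:A}

For $\Re z\ge0$, define $A_z$ by \eqref{mu}. Each factor of $\mu_m(z)$ has the form $(\delta-2z)/(\delta+2z)$ with $\delta\ge b+1$. Hence $|\mu_m(z)|\le1$. The operators $A_z$ are therefore contractions of $L^2(X)$, holomorphic for $\Re z>0$ and strongly continuous for $\Re z\ge0$.

\subsection{Kernel and invariance}

The next proposition is known (\cite{Sa95}, \cite{Z95}). To fix the normalizations we give the proof, by the spectrum generating argument of \cite{BOO96}.

\begin{pro}\label{pro:inv}
If $\Re z>\frac{a(r-1)}2$, then $A_z$ has the kernel $c(z)^{-1}k^{2z-\nu}$. If $\Re z>0$, the bilinear form $\int_X(A_zf)f'$ on $C^\infty(X)$ is invariant under $\pi_z$.
\end{pro}

\begin{proof}
Let $\Re z>\frac{a(r-1)}2$, and let $\beta_m$ be the eigenvalue of $k^{2z-\nu}$ on $\CH_m$. By \eqref{kcov} and the Jacobian formula, the bilinear form with this kernel is invariant under $\pi_z$. Suppose that $m'=m+\be_j$ is a partition, and put
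\[
\delta:=\lambda_{m'}-\lambda_m=2y_j+1=\nu-a(j-1)+2m_j.
\]
For $f\in\CH_m$ and $f'\in\CH_{m'}$, the invariance and \eqref{inf} give
\[
\big(\beta_{m'}(\delta+2z)-\beta_m(\delta-2z)\big)\int_X\xi_Yff'=0.
\]
As $w_j^+(m)>0$, Lemma \ref{lem:mult} shows that the integral is non-zero for some $Y,f,f'$. Since $\beta_0=c(z)\ne0$, we obtain $\beta_m=c(z)\mu_m(z)$. This proves both assertions in this half-plane. The invariance extends to $\Re z>0$ by analytic continuation.
\end{proof}

\subsection{Boundedness and compactness}

\begin{pro}\label{pro:bdd}
Assume \eqref{range}. Then $A_s$ is bounded from $L^p(X)$ to $L^q(X)$. For $p<u<2$, it is compact from $L^u(X)$ to $L^{u'}(X)$, where $u'=u/(u-1)$.
\end{pro}

\begin{proof}
Consider $e^{z^2}A_z$ on the strip $0\le\Re z\le\frac\nu2$. This family is uniformly bounded on $L^2$. On the line $\Re z=\frac\nu2$, its kernel has absolute value $|e^{z^2}/c(z)|$ by Proposition \ref{pro:inv}. This is bounded on that line, by \eqref{c} and Stirling's formula. Stein's interpolation theorem (\cite{S56}), applied between $L^2\to L^2$ and $L^1\to L^\infty$, gives the first assertion, because $\frac1p=\frac12+\frac s\nu$.

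The factors of $\mu_m(s)$ lie in $(0,1)$, and those with $j=1$ have product $O(m_1^{-2s})$. Hence $A_s$ is compact on $L^2$, and $A_s(I-e^{tD})\to0$ in the operator norm of $L^2$ as $t\downarrow0$. These operators are also uniformly bounded from $L^p$ to $L^q$. By the Riesz--Thorin theorem they tend to zero in norm from $L^u$ to $L^{u'}$. Each $A_se^{tD}$ has a smooth kernel and is compact, so $A_s$ is compact.
\end{proof}

We write $Q(f):=\langle A_sf,f\rangle$. This is a continuous non-negative Hermitian form on $L^p(X)$, invariant under $\pi_s$. Approximating $f$ by $e^{tD}f$, we see that
\begin{equation}\label{Q}
Q(f)=\sum_m\mu_m(s)\|f_m\|_2^2\qquad\text{for all }f\in L^p(X).
\end{equation}

\subsection{Compatibility with the Fourier transform on $V$}

For a Schwartz function $\Phi$ on $V$, the integral $\int_V\Delta^z\Phi$ converges absolutely for $\Re z>-(b+1)$ and continues meromorphically to $\C$. It satisfies the functional equation
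\begin{equation}\label{fe}
\int_V\Delta^{2z-\nu}\,\Phi=\pi^{\frac n2-2rz}\,\frac{\Gamma_V(z)}{\Gamma_V(\frac\nu2-z)}\int_V\Delta^{-2z}\,\widehat\Phi.
\end{equation}
See \cite{S67} and \cite{GJ72} for the full matrix algebras, and \cite{BSZ06} for all the cases in \eqref{table}. The constant in \eqref{fe} is determined by the choice $\Phi(x)=e^{-\pi|x|^2}$, for which the left-hand side is $\pi^{n/2-rz}\Gamma_V(z)/\Gamma_V(\frac\nu2)$.

\begin{pro}\label{pro:flat}
Assume \eqref{range}. For $F\in L^p(V)$, define $f(E_x):=h(x)^{\nu/2+s}F(x)$. Then $\|f\|_p=v^{-1/p}\|F\|_p$, and
\[
Q(f)=v^{-1}\pi^{-2rs}\,\frac{\Gamma_V(\frac\nu2+s)}{\Gamma_V(\frac\nu2-s)}\int_V\Delta^{-2s}|\widehat F|^2.
\]
\end{pro}

\begin{proof}
The first identity holds because $p(\frac\nu2+s)=\nu$. For the second, let $F\in C_c^\infty(V)$. Then $h^{\nu/2+z}F$ and $h^{\nu/2+z}\overline F$ extend by zero to smooth functions on $X$, which are entire in $z$. For $\Re z$ large, Proposition \ref{pro:inv} and \eqref{chart} give
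\[
\int_XA_z(h^{\nu/2+z}F)\,h^{\nu/2+z}\overline F=\frac1{v^2c(z)}\int_V\Delta^{2z-\nu}\,\Phi,
\]
where $\Phi(x)=\int_VF(x+x')\overline{F(x')}\ud x'$. We have $\widehat\Phi=|\widehat F|^2$. By \eqref{fe}, \eqref{c} and \eqref{v}, the right-hand side equals
\[
v^{-1}\pi^{-2rz}\,\frac{\Gamma_V(\frac\nu2+z)}{\Gamma_V(\frac\nu2-z)}\int_V\Delta^{-2z}|\widehat F|^2
\]
as a meromorphic function of $z$. Now evaluate at $z=s$, where this integral converges.

For general $F$, take $F_l\in C_c^\infty(V)$ tending to $F$ in $L^p$. By Proposition \ref{pro:bdd}, the sequence $\Delta^{-s}\widehat F_l$ converges in $L^2$. By the Hausdorff--Young inequality, its limit is $\Delta^{-s}\widehat F$.
\end{proof}

\section{Spectral Inequality for $A_s$}\label{sec:key}

Throughout this section we assume \eqref{range}. Our goal is the following theorem.

\begin{thm}[Reverse Inequality]\label{thm:key}
There is $\gamma>0$, depending only on $V$ and $s$, such that for all $f\in L^p(X)$,
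\begin{equation}\label{key}
\sum_iQ(\xi^if)\ge(p-1)Q(f)+\gamma\big(Q(f)-|f_0|^2\big).
\end{equation}
\end{thm}

The proof rests on a study of the rational functions
\[
R_m(t):=\sum_{j=1}^r\sum_{\epsilon=\pm1}\frac{w_j^\epsilon(m)}{t+\epsilon y_j}.
\]
For $m=0$ the sum has a single term, and $R_0(t)=(t+\rho_1)^{-1}$.

\subsection{A product formula}

Put
\[
\phi(y):=\frac{y^2-(t-\frac a2)^2}{y^2-t^2}=1+\frac{a(t-\frac a4)}{y^2-t^2}.
\]

\begin{lem}\label{lem:prod}
As rational functions of $t$,
\begin{equation}\label{prod}
R_m(t)=\frac{t-\frac b2}{ra\,(t-\frac a4)}\Big(1-\prod_{j=1}^r\phi(y_j)\Big).
\end{equation}
\end{lem}

\begin{proof}
Regard the $y_j$ in \eqref{w} as independent variables, and take them generic. Both sides of \eqref{prod} vanish at $t=\infty$. The right-hand side has no pole at $t=\frac a4$, since every $\phi(y_j)$ equals $1$ there. Its remaining poles are simple, and lie at $t=-y$ with $y=\epsilon y_j$. The residue of $\phi(y_j)$ at this point is $-a(y+\frac a4)/(2y)$. Hence the residue of the right-hand side is
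\[
\frac{y+\frac b2}{ra\,(y+\frac a4)}\cdot\frac{a(y+\frac a4)}{2y}\prod_{i\ne j}\frac{y_i^2-(y+\frac a2)^2}{y_i^2-y^2}=w_j^\epsilon(m).
\]
This proves \eqref{prod} for generic $y_j$. For a partition $m$, the numbers $y_j^2$ are distinct, and $y_j=0$ occurs only if $b=0$. So the coefficients \eqref{w} are continuous at that point, and the identity specializes.
\end{proof}

For $1\le l\le r$, put
\[
S_l(y_1,\dots,y_l):=\sum_{j=1}^l\frac1{y_j^2-t^2}\prod_{i<j}\phi(y_i).
\]
The sum telescopes to
\begin{equation}\label{S}
\prod_{j=1}^l\phi(y_j)=1+a\big(t-\tfrac a4\big)S_l.
\end{equation}
Differentiating \eqref{S} and cancelling $a(t-\frac a4)$, we get the identity of rational functions
\begin{equation}\label{dS}
\frac{\partial S_l}{\partial y_j}=-\frac{2y_j}{(y_j^2-t^2)^2}\prod_{i\le l,\ i\ne j}\phi(y_i).
\end{equation}

\begin{lem}\label{lem:tele}
Let $1\le l\le r$, and suppose that $m_j=0$ for $j>l$. Then
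\begin{equation}\label{tele}
R_m(t)=\frac{r-l}{r(t+\rho_{l+1})}+\frac{(\rho_l-t)(t+\rho_{r+1})}{r(t+\rho_{l+1})}\,S_l(y_1,\dots,y_l).
\end{equation}
\end{lem}

\begin{proof}
For $j>l$ we have $y_j=\rho_j$ and $\rho_j\pm\frac a2=\rho_{j\mp1}$. Therefore
\[
\prod_{j>l}\phi(y_j)=\prod_{j>l}\frac{(\rho_{j-1}-t)(\rho_{j+1}+t)}{(\rho_j-t)(\rho_j+t)}
=\frac{\rho_l-t}{\rho_r-t}\cdot\frac{t+\rho_{r+1}}{t+\rho_{l+1}}.
\]
Since $\rho_r=\frac b2$, formula \eqref{prod} becomes
\[
ra\big(t-\tfrac a4\big)R_m(t)=t-\rho_r+\frac{(\rho_l-t)(t+\rho_{r+1})}{t+\rho_{l+1}}\prod_{j\le l}\phi(y_j).
\]
Now insert \eqref{S}, and use the identity
\[
(t-\rho_r)(t+\rho_{l+1})+(\rho_l-t)(t+\rho_{r+1})=a(r-l)\big(t-\tfrac a4\big).\qedhere
\]
\end{proof}

\subsection{Comparison with the trivial $K$-type}

\begin{pro}\label{pro:gap}
Let $t=s+\frac12$. Then $\sup_{m\ne0}R_m(t)<R_0(t)$.
\end{pro}

\begin{proof}
By \eqref{range} and \eqref{ab},
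\begin{equation}\label{t}
0<t<\frac b2+1,\qquad \alpha:=t+\rho_{r+1}=s+\frac{b+1-a}2>0.
\end{equation}
The last inequality says that $\frac a2-t<\frac b2$. It follows that
\begin{equation}\label{pos}
y^2-t^2>0\ \text{ and }\ \phi(y)>0\qquad\text{whenever }y>t\text{ and }y\ge\tfrac b2.
\end{equation}

It suffices to bound the supremum over the partitions with exactly $l$ non-zero parts, for each $l$ with $1\le l\le r$. For such $m$ and for $j\le l$, we have
\[
y_j\ge\rho_j+1\ge\tfrac b2+1>t.
\]
So the right-hand side of \eqref{tele} is regular at $t$, and $S_l(y_1,\dots,y_l)>0$ by \eqref{pos}.

Suppose first that $\rho_l\le t$. Then the second term in \eqref{tele} is not positive, and
\[
R_m(t)\le\frac1r\cdot\frac{r-l}{\alpha+\frac a2(r-l)}<\frac1r\cdot\frac r{\alpha+\frac a2r}=R_0(t).
\]
The strict inequality holds because $\alpha>0$. The second expression does not depend on $m$.

Suppose next that $\rho_l>t$. Then \eqref{pos} applies to every coordinate on the whole region $\{y_j\ge\rho_j,\ 1\le j\le l\}$. By \eqref{dS}, the function $S_l$ is strictly decreasing in each variable there. Hence
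\[
S_l(y_1,\dots,y_l)\le S_l(\rho_1+1,\dots,\rho_l+1)<S_l(\rho_1,\dots,\rho_l).
\]
The coefficient of $S_l$ in \eqref{tele} is positive, and \eqref{tele} holds with the same $l$ for the zero partition. Thus $R_m(t)\le R_{\be_1+\dots+\be_l}(t)<R_0(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

Let $t=s+\frac12$. Whenever $w_j^\epsilon(m)\ne0$, formula \eqref{mu} gives
\[
\frac{\mu_{m+\epsilon\be_j}(s)}{\mu_m(s)}=\frac{\epsilon y_j+\frac12-s}{\epsilon y_j+\frac12+s}=1-\frac{2s}{t+\epsilon y_j}.
\]
This includes the case $b=0$, $j=r$, $m_r=0$, in which $y_r=0$. By Lemma \ref{lem:mult}, the operator $\sum_i\xi^iA_s\xi^i$ acts on $\CH_m$ by the scalar $\mu_m(s)(1-2sR_m(t))$. Moreover,
\[
1-2sR_0(t)=1-\frac{2s}{\frac\nu2+s}=p-1.
\]
Put $\gamma:=2s\big(R_0(t)-\sup_{m\ne0}R_m(t)\big)$, which is positive by Proposition \ref{pro:gap}. Since all the $\mu_m(s)$ are positive, \eqref{key} holds for $K$-finite $f$. These functions are dense in $L^p(X)$, and both sides of \eqref{key} are continuous by Proposition \ref{pro:bdd}. \qed

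\section{Theorems \ref{thm:V} and \ref{thm:X}, and Corollary \ref{cor:sob}}\label{sec:proof}

\subsection{Second variation}

\begin{lem}\label{lem:var}
Let $p\le u<2$, and let $f$ be a local maximizer of $Q(f)/\|f\|_u^2$ in $L^u(X)$ with $\|f\|_u=1$. If the measure $|f|^u\ud E$ is centered, then
\begin{equation}\label{var}
\gamma\big(Q(f)-|f_0|^2\big)\le(u-p)\,Q(f).
\end{equation}
\end{lem}

\begin{proof}
For small real $\varepsilon$, the function $1+\varepsilon\xi^i$ is uniformly positive. As $\int\xi^i|f|^u=0$, Taylor's formula gives
\[
\|(1+\varepsilon\xi^i)f\|_u^2=1+(u-1)\varepsilon^2\int_X(\xi^i)^2|f|^u+O(|\varepsilon|^3).
\]
By hypothesis, $Q((1+\varepsilon\xi^i)f)\le Q(f)\|(1+\varepsilon\xi^i)f\|_u^2$. Add the inequalities for $\varepsilon$ and $-\varepsilon$, and compare the terms of order $\varepsilon^2$. This gives
\[
Q(\xi^if)\le(u-1)Q(f)\int_X(\xi^i)^2|f|^u.
\]
Summing over $i$ and using \eqref{xixi}, we get $\sum_iQ(\xi^if)\le(u-1)Q(f)$. Since $L^u(X)\subset L^p(X)$, Theorem \ref{thm:key} applies to $f$ and yields \eqref{var}.
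\end{proof}

\subsection{Proof of Theorem \ref{thm:X}}

We first prove \eqref{contr}. For $p<u<2$, put
\[
M_u:=\sup\{Q(f)\mid\|f\|_u\le1\}\ge1.
\]
By Proposition \ref{pro:bdd}, $Q$ is weakly sequentially continuous on $L^u(X)$. So the supremum is attained at some $f$, and $\|f\|_u=1$.

We claim that $|f|^u\ud E$ is centered. Since $Q$ is invariant under $\pi_s$, maximality gives $\|\pi_s(g)f\|_u\ge1$ for all $g\in G$. A change of variables shows that
\[
\|\pi_s(g)f\|_u^u=\int_XN_{g^{-1}}^{\,2\nu(u/p-1)}\,|f|^u.
\]
Take $g=\exp(\varepsilon Y)$ and differentiate at $\varepsilon=0$. As $u\ne p$, we get $\int\xi_Y|f|^u=0$ for all $Y\in\fp$, which proves the claim.

Now Lemma \ref{lem:var} applies. Since $|f_0|\le\|f\|_u=1$, it gives $\gamma(M_u-1)\le(u-p)M_u$. For $u-p<\gamma$ this means
\[
M_u\le\frac\gamma{\gamma-(u-p)}.
\]
The constant $\gamma$ does not depend on $u$, so $M_u\to1$ as $u\downarrow p$. For a bounded function $f'$, we let $u\downarrow p$ in $Q(f')\le M_u\|f'\|_u^2$ and obtain $Q(f')\le\|f'\|_p^2$. By density, \eqref{contr} holds on $L^p(X)$.

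The Cauchy--Schwarz inequality for $Q$ shows that the norm of $A_s$ from $L^p$ to $L^q$ is at most one. It equals one because $A_s1=1$. By invariance, equality holds in \eqref{contr} for the functions $c\,\pi_s(g)1=c\,N_g^{-\nu-2s}$.

Conversely, let $f$ be a local maximizer of $Q(f)/\|f\|_p^2$ with $\|f\|_p=1$. The image of the measure $|f|^p\ud E$ under $g$ is $|\pi_s(g^{-1})f|^p\ud E$. By Lemma \ref{lem:center}, it is centered for some $g$. The function $f':=\pi_s(g^{-1})f$ is again a local maximizer. Lemma \ref{lem:var} with $u=p$, together with \eqref{Q}, gives
\[
\sum_{m\ne0}\mu_m(s)\|f'_m\|_2^2\le0.
\]
Hence $f'$ is a constant $c$, and $f=c\,N_g^{-\nu-2s}$. This applies in particular to every global maximizer. \qed

\subsection{Proof of Theorem \ref{thm:V}}

We have $\frac2p=1+\frac{2s}\nu$. By Proposition \ref{pro:flat}, inequality \eqref{contr} is therefore equivalent to
\[
\int_V\Delta^{-2s}|\widehat F|^2\le\pi^{2rs}\,v^{-2s/\nu}\,\frac{\Gamma_V(\frac\nu2-s)}{\Gamma_V(\frac\nu2+s)}\,\|F\|_p^2.
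\]
By \eqref{v} and $n=r\nu$, the constant here is $C_s$. By \eqref{chart}, the function $f=c\,N_g^{-\nu-2s}$ corresponds to $F=c\,h_g^{-\nu/2-s}$. \qed

\subsection{Proof of Corollary \ref{cor:sob}}

Theorem \ref{thm:V} says that the operator $BF:=\Delta^{-s}\widehat F$ from $L^p(V)$ to $L^2(V)$ has norm $C_s^{1/2}$. For a Schwartz function $F$, Parseval's formula gives $B^*(\Delta^s\widehat F)=F$. This proves Part (1). The functions $\Delta^s\widehat F$ are dense in $L^2(V)$, so the constant is best possible.

In Parts (2) and (3) we may assume that $f$ is $K$-finite; the general case follows by truncation and Fatou's lemma. For $f'\in L^p(X)$, the Cauchy--Schwarz inequality and \eqref{Q} give
\[
|\langle f,f'\rangle|^2\le Q(f')\sum_m\mu_m(s)^{-1}\|f_m\|_2^2.
\]
Together with \eqref{contr}, this proves Part (2). Equality holds for constants.

If $\|f\|_2=1$, both sides of Part (2) equal $1$ at $s=0$. Their derivatives in $s$ at that point are
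\[
\frac2\nu\int_X|f|^2\log|f|^2\qquad\text{and}\qquad
\sum_m\sum_{j=1}^r\sum_{i=0}^{m_j-1}\frac{4\,\|f_m\|_2^2}{\nu-a(j-1)+2i},
\]
respectively. Comparing them proves Part (3). Finally, take $f$ proportional to $1+\varepsilon\xi^1$. Both sides of Part (3) are then $2\varepsilon^2\|\xi^1\|_2^2+O(|\varepsilon|^3)$, so the constant $2\nu$ cannot be decreased. \qed

\end{document}
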